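# Counting solutions modulo $p^k$ is no harder than counting them modulo $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix the number $n$ of variables. We show that counting the solutions of an arbitrary polynomial system modulo $p^k$, and even computing its entire Igusa zeta function, reduces in deterministic polynomial time to counting solutions of $n$-variable systems over $\mathbb F_p$. Both can therefore be done in time $\sqrt p$ times a polynomial in the input size. Solvability over $\mathbb Z/p^k$, $\mathbb Z_p$ and $\mathbb Q_p$ can be decided in randomized polynomial time, with $p$ in binary. No assumption is made on the degrees, the singularities or the prime.

## 1. Introduction

Let $f=(f_1,\dots,f_m)$ be nonzero polynomials in $\mathbb Z[x_1,\dots,x_n]$. Let $L\ge2$ bound $m$, the degrees, and the bit lengths of the coefficients. For a prime $p$, let $N_k$ be the number of common zeros in $(\mathbb Z/p^k)^n$. All the $N_k$ are encoded by Igusa's local zeta function
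$$Z(T)=\int_{\mathbb Z_p^n}T^{\min_i v(f_i(x))}dx=\sum_{k\ge0}\big(p^{-nk}N_k-p^{-n(k+1)}N_{k+1}\big)T^k,$$
where $v$ is the $p$-adic valuation. It is a rational function [Ig, De]. Computing $N_1$ is #P-hard when $n$ varies, so **$n$ is fixed throughout, and all implied constants may depend on it.**

### Previous results

- For $n=1$, Kopp, Randall, Rojas and Zhu [KRRZ] compute $N_k$ in randomized time $(Lk\log p)^{O(1)}$. Dwivedi, Mittal and Saxena [DMS] removed the randomness. Dwivedi and Saxena [DS] compute $Z$ in polynomial time.
- For plane curves of the special form $g(x_1)+h(x_2)=0$, Robelle, Rojas and Zhu [RRZ] compute $N_k$ in randomized time $(Lk)^{O(1)}p^{1/2+\varepsilon}$. They leave arbitrary curves open. (An earlier unpublished report by the same authors had announced a general bound.)
- When the *degree* is also fixed, Chakrabarti and Saxena [CS] describe the roots modulo $p^k$ in time polynomial in $k$ and $p$, and compute $Z$.
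- When $k$ is also fixed, Chakrabarti, Dwivedi and Saxena [CDS] find a solution in randomized polynomial time. This extends the case $k=1$ of Huang and Wong [HW].
- Chistov and Karpinski [CK, Ch] reduce solvability over $\mathbb Z_p$ to solvability modulo $p^k$ with $k=L^{O(1)}$.

The basic method for counting lifts roots one digit at a time along a tree (see also [BD]). This tree can grow exponentially in $k$ when singularities are not isolated. To my knowledge, no algorithm polynomial in both the degree and $k$ had been established, even for $n=2$ and $p=2$.

### New results

**Theorem A.** *There is a deterministic algorithm that computes $Z(T)$ in time $(L\log p)^{O(1)}$, given an oracle that counts the solutions in $\mathbb F_p^n$ of polynomial systems in $n$ variables. Each query has $L^{O(1)}$ equations of degree $L^{O(1)}$. With the same oracle, $N_k$ can be computed in time $(Lk\log p)^{O(1)}$.*

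The oracle is the case $k=1$ of the problem, so in every dimension the two counting problems are polynomial-time equivalent. For $n=1$ the oracle is a gcd with $x^p-x$, and we recover the polynomial-time results above.

**Theorem B.** *With no oracle, $Z(T)$ can be computed deterministically in time $(L\log p)^{O(1)}\sqrt p$, and $N_k$ in time $(Lk\log p)^{O(1)}\sqrt p$.*

**Theorem C.** *In randomized time $(Lk\log p)^{O(1)}$ one can decide whether $f$ has a zero modulo $p^k$, and find one if it does. In randomized time $(L\log p)^{O(1)}$ one can decide whether $f$ has a zero in $\mathbb Z_p^n$, and whether it has one in $\mathbb Q_p^n$. For fixed $p$ these algorithms are deterministic.*

**Theorem D.** *There is an integer $S=L^{O(1)}$, independent of $p$, such that $Z(T)\prod_{a,b=1}^S(1-p^{-a}T^b)^n$ is a polynomial of degree at most $S+nS^3$.*

For example, a monic divisor of fixed degree $t$ of a univariate polynomial is a solution of $t$ equations in $t$ unknowns. So such divisors modulo $p^k$ can be found in randomized polynomial time for unbounded $k$.

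The exponents in our bounds grow at least exponentially with $n$, and we make no claim of practicality.

### Method

We adjoin derivatives and discriminants to $f$, as in Collins's cylindrical decomposition [Co]. We then group points according to the leading $p$-adic digits of these polynomials. Each group is a "twisted box" of explicit volume, in the spirit of cell decomposition [De] and Hensel minimality [CHR].

The essential point is quantitative: only $O(1+\log_pL)$ digits are needed, even under wild ramification (§§2–3). For small $p$ the boxes can be listed (§4). For large $p$ they are the $\mathbb F_p$-points of computable varieties (§6). A polyhedral argument then bounds the degree of $Z$ (§7).

**Conventions.** Let $C=\overline{\mathbb Q}_p$, with valuation ring $O$ and $|p|=1/p$. The maximum norm of a vector, or of the coefficients of a polynomial, is written $\|\cdot\|$. A quantity is *small* if it is at most $L^{O(1)}$, independently of $p$ and $k$. The degree of a constructible set is the sum of the degrees of the components of its closure. We use Bézout's inequality [He] freely, and $0\in\mathbb N$.

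## 2. Two lemmas in one variable

Fix an integer $D\ge2$. Put $\Lambda=1$ if $p>D+1$. Otherwise let $\Lambda$ be the least power of $p$ that is at least $(D+1)^3$. In both cases $\Lambda\le(D+1)^4$.

The first lemma is a $p$-adic analogue of Thom's lemma, with a loss polynomial in $D$.

**Lemma 1.** *Let $\mathcal H\subset C[y]$ be a finite set of polynomials of degree at most $D$, not all constant, containing every nonzero derivative of its members. Suppose no member vanishes at $a$. Let $\rho=\min_{g'\ne0}|g(a)/g'(a)|$, attained by $g_*\in\mathcal H$, and let $0<\varepsilon\le\Lambda^{-2}$. Then:*

1. *No member of $\mathcal H$ vanishes on the disc $|b-a|<\rho/\Lambda$.*
2. *The set $\{b:|g(b)/g(a)-1|<\varepsilon\text{ for all }g\in\mathcal H\}$ is the disc $|b-a|<\varepsilon\rho$.*
3. *The polynomial $g_*$ maps that disc bijectively onto $\{w:|w/g_*(a)-1|<\varepsilon\}$.*

*Proof.* Choose $\pi\in C$ with $|\pi|=\rho$, and write $g(a+\pi t)/g(a)=1+\sum_{l\ge1} c_lt^l$. Since $|g^{(l)}(a)/g(a)|\le\rho^{-l}$, we have $|c_l|\le|l!|^{-1}\le\Lambda^{l-1}$ for $l\le D$. For $g_*$ we have $|c_1|=1$. Hence
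$$|g(b)/g(a)-1|\le|b-a|/\rho\quad\text{if }|b-a|<\rho/\Lambda,\qquad\text{with equality for }g_*.\tag{1}$$
This proves part 1 and one inclusion in part 2. Part 3 follows from the Newton polygon of $\sum c_lt^l-u$ for $|u|<\varepsilon$.

For the other inclusion, let $b$ lie in the set of part 2, and put $G(t)=g_*(a+(b-a)t)$. The coefficients of $t^l$ in $G(t)$ and $G(t+1)$ are $g_*^{(l)}(a)(b-a)^l/l!$ and $g_*^{(l)}(b)(b-a)^l/l!$. Therefore
$$\|G(t+1)-G(t)\|<\varepsilon\|G\|.$$
One recovers $G(t)-G(0)$ from $G(t+1)-G(t)$ by the linear map
$$t^l\mapsto\frac1{l+1}\sum_{i=0}^l\binom{l+1}iB_it^{l+1-i}\qquad(l<D),$$
where the $B_i$ are the Bernoulli numbers. By von Staudt–Clausen, this map has norm at most $pD$, and at most $1$ if $p>D+1$. So its norm is at most $\Lambda$.

Thus $\|G-G(0)\|<\Lambda\varepsilon\|G\|\le\|G\|$, which forces $\|G\|=|G(0)|$. The coefficient of $t$ now gives $|b-a|<\Lambda\varepsilon\rho\le\rho/\Lambda$. The equality in (1) improves this to $|b-a|<\varepsilon\rho$. ∎

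An *analytic function* on $|t|<R$ will mean a power series converging there, with coefficients in a finite extension of $\mathbb Q_p$. If such a function $u$ has no zero in the disc, its Newton polygon gives
$$|u(t)/u(0)-1|\le|t|/R.\tag{2}$$

The second lemma is a version of a theorem of Dwork and Robba [DR]. We prove the form we need.

**Lemma 2.** *Let $Q(t,y)$ be a polynomial in $y$ of degree between $1$ and $D$, with coefficients analytic on $|t|<R$. Suppose its leading coefficient and discriminant have no zeros there. Then its roots $a_i(t)\in C[[t]]$ are analytic on $|t|<R/\Lambda$.*

*Proof.* Exhaust the disc by closed discs and rescale. We may then assume that $Q$ is monic with unit discriminant over the Tate algebra $\mathcal T$ of $|t|\le1$, over a finite extension of $\mathbb Q_p$. We must prove convergence on $|t|<1/\Lambda$.

Let $F$ be the completion of $\operatorname{Frac}\mathcal T$ for the Gauss norm. The derivation $\partial=d/dt$ extends continuously to $F$, and then uniquely to $\overline F$. The map
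$$\tau(\varphi)=\sum_l(\partial^l\varphi/l!)\,\xi^l$$
is a ring homomorphism $\overline F\to\overline F[[\xi]]$. For $\lambda\ge1$, let $\mathcal R_\lambda$ be the ring of series $\sum c_l\xi^l$ with $|c_l|\le\lambda^l$. Its elements with $|c_0|=1$ are units.

Say that a subfield of $\overline F$ *has bound $\lambda$* if $\tau(\varphi)\in\varphi\mathcal R_\lambda$ for all its elements $\varphi$. This condition holds with $\lambda=1$ on $\mathcal T$, and passes to quotients and limits. So $F$ has bound $1$. Suppose an algebraic extension $F_1$ of $F$ has bound $\lambda$. We consider two kinds of extension $F_2=F_1(\theta)$.

*Unramified extensions.* Choose $\theta$ with monic integral minimal polynomial $P$ whose reduction is separable and irreducible. Since $|P'(\theta)|=1$, the $\xi$-adic Newton iteration for $\tau(P)$, started at $\theta$, stays in $\mathcal R_\lambda$. So $\tau(\theta)\in\mathcal R_\lambda$. Each $\varphi\in F_2$ is $\sum b_i\theta^i$ with $b_i\in F_1$ and $|b_i|\le|\varphi|$. Hence $F_2$ has bound $\lambda$.

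*Kummer extensions of prime degree $\ell$.* Here $\theta^\ell=a\in F_1$, and $F_1$ contains the $\ell$-th roots of unity. Expand $\tau(\theta)/\theta=(\tau(a)/a)^{1/\ell}$ by the binomial series. It lies in $\mathcal R_\lambda$ if $\ell\ne p$. It lies in $\mathcal R_{p^2\lambda}$ if $\ell=p$, because $|\binom{1/p}i|\le p^{2i}$. For $\varphi=\sum_{i<\ell}b_i\theta^i$, Fourier inversion over the Galois group gives $|b_i\theta^i|\le|\varphi|/|\ell|$. So $F_2$ has bound $\lambda$ if $\ell\ne p$, and bound $p^3\lambda$ if $\ell=p$.

The maximal tame extension $F^t$ is built from unramified steps and Kummer steps with $\ell\ne p$, so it has bound $1$. Its absolute Galois group is pro-$p$ [Ne, Ch. II, §9], and it contains the $p$-th roots of unity. Adjoining a root of $Q$ to $F^t$ therefore gives a tower of $c$ Kummer extensions of degree $p$, where $p^c\le D$. The resulting field has bound $p^{3c}\le\Lambda$.

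Finally, $\partial$ extends to the étale algebra $\mathcal T[y]/(Q)$. The characteristic polynomial of $\partial^ly/l!$ has coefficients in $\mathcal T$. We have shown that its roots in $\overline F$ have absolute value at most $\kappa\Lambda^l$, with $\kappa$ independent of $l$. Setting $t=0$ does not increase the absolute values of its coefficients, so the same bound holds for the roots of the specialized polynomial. These roots are the $l$-th Taylor coefficients of the $a_i$. ∎

## 3. Decomposition into boxes

Put $\mathcal P_n=\{x_n,f_1,\dots,f_m\}$. For $j=n,\dots,1$, define:

- $\mathcal G_j$, the set of nonzero polynomials $\partial^lP/\partial x_j^l$ with $P\in\mathcal P_j$ and $l\ge0$;
- $Q_j\in\mathbb Z[x_1,\dots,x_j]$, the primitive squarefree part of $\prod_{g\in\mathcal G_j}g$;
- $\Delta_j=\operatorname{Res}_{x_j}(Q_j,\partial Q_j/\partial x_j)$, which is nonzero;
- $\mathcal P_{j-1}=\{x_{j-1},\Delta_j\}$, if $j>1$.

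Up to sign, $\Delta_j$ is the product of the leading coefficient and the discriminant of $Q_j$ in $x_j$.

Let $\mathcal G$ be the disjoint union of the $\mathcal G_j$. For $g\in\mathcal G_j$ write $g'=\partial g/\partial x_j$. Let $M=|\mathcal G|$, let $D\ge2$ bound the total degrees of all $g$ and $Q_j$, and let $h$ bound the bit lengths of their coefficients. Since $n$ is fixed, standard bounds for resultants and factors show that $M,D,h$ are small, and $\mathcal G$ can be computed in polynomial time.

Put $U_j=\{x\in C^j:Q_1\cdots Q_j\ne0\}$ and $\varepsilon_j=\Lambda^{-2(n+1-j)}$. For $z\in(C^\times)^{\mathcal G}$, define the *box of level $j$*
$$B_j(z)=\{x\in C^j:\ |g(x)/z_g-1|<\varepsilon_i\ \text{ for all }i\le j,\ g\in\mathcal G_i\}\subset U_j .$$
The sets $B_0(z)$ and $U_0$ are a single point. Since $\{u:|u-1|<\varepsilon_i\}$ is a group, two boxes of the same level are equal or disjoint. Put
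$$\rho_j(z)=\min\{|z_g/z_{g'}|:g\in\mathcal G_j,\ g'\ne0\}.$$

**Theorem 3.** *Suppose $B_j(z)\ne\emptyset$. Then the fibre of $B_j(z)$ over every point $y\in B_{j-1}(z)$ is an open disc of radius $\varepsilon_j\rho_j(z)$. If $z$ and $y$ have coordinates in $\mathbb Q_p$, this disc contains a point of $\mathbb Q_p$.*

*Proof.* We use induction on $j$, and prove the following statement at the same time.

> $(*)_j$: Any two points of $B_j(z)$ are $\gamma(0)$ and $\gamma(1)$ for some analytic map $\gamma$ into $U_j$, defined on a disc $|t|<R$ with $R>1/(\Lambda\varepsilon_j)$.

This is trivial for $j=0$. Let $(x,b_0)\in B_j(z)$ and $y\in B_{j-1}(z)$. Join $x$ to $y$ by a map $\gamma$ as in $(*)_{j-1}$. Then $\Delta_j\circ\gamma$ has no zeros. By Lemma 2, the roots $a_i(t)$ of $Q_j(\gamma(t),\cdot)$ are analytic on a disc of radius
$$R>1/(\Lambda^2\varepsilon_{j-1})=1/\varepsilon_j,$$
and their differences have no zeros there.

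Number the roots so that $a_1(0)$ is nearest to $b_0$, and put $b(t)=b_0+a_1(t)-a_1(0)$. Then $b(t)-a_1(t)$ is a nonzero constant. For $i\ne1$, applying (2) to $a_1-a_i$ gives
$$|(b(t)-a_i(t))-(b_0-a_i(0))|<|a_1(0)-a_i(0)|\le|b_0-a_i(0)|.$$
So $b(t)\ne a_i(t)$, and the curve $(\gamma(t),b(t))$ stays in $U_j$.

Apply (2) to each $g\in\mathcal G_j$ along this curve. Since $1/R<\varepsilon_j$, we obtain $(y,b(1))\in B_j(z)$. Thus the fibre over $y$ is nonempty. By Lemma 1(2), it is a disc of the stated radius.

To prove $(*)_j$, let $b(1)+\eta$ be any point of this fibre, so that $|\eta|<\varepsilon_j\rho_j(z)$. By (2), each $|g|$ is constant along the curve. Lemma 1(1) therefore shows that $(\gamma(t),b(t)+\eta t)\in U_j$ whenever $|t|<R$ and $|\eta t|<\rho_j(z)/\Lambda$. These conditions define a disc of radius greater than $1/(\Lambda\varepsilon_j)$, as required.

Finally, suppose $z$ and $y$ are defined over $\mathbb Q_p$. By Lemma 1(3), the fibre contains exactly one $b$ with $g_*(y,b)=z_{g_*}$. The fibre and this equation are Galois-stable, so $b\in\mathbb Q_p$. ∎

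Call $B_j(z)$ *rational* if it is nonempty and $z\in(\mathbb Q_p^\times)^{\mathcal G}$. For $e\in\mathbb N^{\mathcal G}$, let $c(e)$ be the number of rational boxes of level $n$ with $v(z_g)=e_g$ for all $g$. It is finite. Define integers $r_j\ge1$ by $p^{-r_j}=\varepsilon_j/p$, and put
$$\sigma_j(e)=\max_{g\in\mathcal G_j,\ g'\ne0}(e_g-e_{g'}),\qquad w(e)=\sum_j\big(r_j+\sigma_j(e)\big),\qquad o(e)=\min_ie_{f_i}.$$

By Theorem 3 and Fubini, the $\mathbb Q_p$-points of each box counted by $c(e)$ have measure $p^{-w(e)}$. Since $x_1,\dots,x_n\in\mathcal G$, these sets partition $U_n\cap\mathbb Z_p^n$, which has measure $1$. Therefore
$$Z(T)=\sum_ec(e)p^{-w(e)}T^{o(e)},\qquad p^{-nk}N_k=\sum_{o(e)\ge k}c(e)p^{-w(e)}.\tag{3}$$

**Lemma 4.** *Let $t$ be the least integer with $2^t>MnD$, and put $K=h+nD(nk+t)$. Then*
$$N_k=\Big\lceil p^{nk}\sum_{e\in\{0,\dots,K\}^{\mathcal G},\ o(e)\ge k}c(e)p^{-w(e)}\Big\rceil.\tag{4}$$

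*Proof.* Let $0<\theta\le1$. A monic univariate polynomial of degree at most $D$ has absolute value at least $\theta^D$, except at points within distance less than $\theta$ of a root. In $\mathbb Z_p$ those points have measure at most $D\theta$.

By induction on the number of variables, each $g\in\mathcal G$ satisfies $|g|\ge|a|\theta^{nD}$ outside a set of measure $nD\theta$, where $a$ is its lexicographically leading coefficient. Here $v(a)\le h$. Take $\theta=p^{-nk-t}$. The terms omitted from (3) then sum to at most $MnD\theta<p^{-nk}$. ∎

## 4. Small primes

Call a rational box *admissible* if the valuations defining it lie in $[0,K]$.

**Proposition 5.** *One integer point in each admissible box can be found deterministically in time $(LKp)^{O(1)}$.*

*Proof.* We proceed level by level. Let $a\in\mathbb Z^{j-1}$ be the chosen point of an admissible box of level $j-1$. By Theorem 3, *every* admissible box of level $j$ over that box has a nonempty fibre over $a$. The $\mathbb Q_p$-points of this fibre form a coset $b+p^{r_j+\sigma(b)}\mathbb Z_p\subset\mathbb Z_p$, where
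$$\sigma(b)=\max_{g\in\mathcal G_j,\ g'\ne0}v\big(g(a,b)/g'(a,b)\big)\le K.$$
Use the same formula for $\sigma(b)$ at other points $b$, with $\sigma(b)=\infty$ if $Q_j(a,b)=0$.

Build a tree of cosets starting from $\mathbb Z_p$. Split $b+p^l\mathbb Z_p$, where $0\le b<p^l$, into its $p$ subcosets whenever $l<r_j+\min(\sigma(b),K)$.

A coset with $l\ge r_j+\sigma(b)$ lies in a single fibre. So every coset strictly containing an admissible fibre is split, while the fibre itself is not. The admissible fibres are therefore exactly the leaves whose representatives satisfy $v(g(a,b))\le K$ for all $g\in\mathcal G_j$.

It remains to bound the tree. The logarithmic derivative of a polynomial is $\sum1/(y-\alpha)$, summed over its roots. Hence some root of $Q_j(a,\cdot)$ lies within distance $p^{-\sigma(b)}$ of $b$. For a split coset this distance is less than $p^{r_j-l}$. So at most $Dp^{r_j}\le Dp\Lambda^{2n}$ cosets are split at each depth, and the depth is at most $r_j+K$. There are $n$ levels, so the total work is polynomial. ∎

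With (4), this already computes $N_k$ in time $(Lkp)^{O(1)}$.

## 5. The varieties of leading terms

Let $\mathcal F\subset\mathcal G$ contain $x_1,\dots,x_n$, and let $e\in\mathbb Z^{\mathcal F}$. Let $X_e$ be the set of points $(z_0,(z_g)_{g\in\mathcal F})$ with
$$z_g=p^{-e_g}g(x),\qquad z_0\prod_gz_g=1,$$
for some $x\in C^n$. It is a closed irreducible variety of dimension $n$ and degree at most $\delta=((M+1)D)^n$. Its $O$-points correspond exactly to the $x$ with $v(g(x))=e_g$ for all $g\in\mathcal F$.

Let $V_e\subset(\overline{\mathbb F}_p^\times)^{\mathcal F}$ be the set of reductions of these $O$-points, with $z_0$ omitted. In tropical geometry, $V_e$ is called an initial degeneration.

We use the following standard fact. If $Y$ is an irreducible projective variety over $C$, the reductions of its points form a projective variety of the same dimension and no larger degree. Indeed, they form the support of the special fibre of the flat closure of $Y$. In particular, $\dim V_e\le n$ and $\deg V_e\le\delta$.

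The next lemma is an ultrametric form of the projection argument of Ji, Kollár and Shiffman [JKS].

**Lemma 6.** *Let $Y\subset C^s$ be closed and irreducible, of degree at most $d$. Let $z\in O^s$ and $0\ne a\in O$. If no $y\in Y$ satisfies $\|y-z\|<|a|$, then some polynomial $H$ over $O$, of degree at most $d$, vanishes on $Y$ and has $|H(z)|=|a|^d$.*

*Proof.* It suffices to treat $z=0$ and $a=1$. Indeed, if $H_1$ works for $(Y-z)/a$, then $a^dH_1((y-z)/a)$ works for $Y$.

Let $r=\dim Y<s$, and let $Y_0$ be the reduction of the projective closure $\overline Y$. The origin is not in $Y_0$. The cone joining the origin to $Y_0$ has dimension at most $r+1$. Choose a linear projection $\bar\pi$ to $\mathbb P^{r+1}$ whose centre misses this cone. Then $\bar\pi(0)\notin\bar\pi(Y_0)$.

Lift $\bar\pi$ to a projection $\pi$ over $O$. Then $\pi(\overline Y)$ is a hypersurface of degree at most $d$, with reduction $\bar\pi(Y_0)$. Scale its equation $H_0$ so that $\|H_0\|=1$. The reduction of the hypersurface is the zero set of $\overline{H_0}$, so $H(y)=H_0(\pi(1,y))$ works. ∎

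## 6. Large primes

In this section $p>p_0$. Here $p_0\ge D+1$ is a small number, chosen large enough for each application of Lemma 7 below. Then $\Lambda=1$ and $\varepsilon_j=1$, so by definition
$$c(e)=\#V_e(\mathbb F_p)\qquad(\text{for }\mathcal F=\mathcal G).$$
The difficulty is that $V_e$ lies in a space of unbounded dimension $M$.

We use quantifier elimination over $\overline{\mathbb F}_p$ for prenex formulas with coefficients in $\mathbb F_p$ and a bounded number of variables [He, FGM]. It takes deterministic polynomial time. The number and degrees of the output polynomials are polynomially bounded in terms of those of the input. It lets us compute projections and dimensions of constructible sets, and write such a set as a disjoint union of sets $\{h_1=\dots=h_u=0,\ h_0\ne0\}$. We nest these operations only to bounded depth.

For a vector $y=(y_1,\dots,y_u)$, put $\ell_\lambda(y)=\sum_i\lambda^{i-1}y_i$. For a tuple $\boldsymbol\lambda$, let $\ell_{\boldsymbol\lambda}$ be the tuple of the forms $\ell_{\lambda_i}$.

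**Lemma 7.** *Let $W$ be an affine variety over $\overline{\mathbb F}_p$, of dimension at most $r$ and degree at most $d_0$. Let $F:W\to\mathbb A^u$ be given by polynomials of degree at most $d_1$, where $d_1\ge1$. Put $A=ud_0d_1^t$, and suppose $p>A$. Then for some $\boldsymbol\lambda\in\{0,\dots,A\}^t$, the set $\{F\ne0,\ \ell_{\boldsymbol\lambda}\circ F=0\}$ has dimension at most $r-t$. In particular it is empty if $t>r$.*

*Proof.* Choose the $\lambda_i$ in turn. By Bézout, the current set has at most $d_0d_1^t$ components. Pick a point on each. At each such point, $\ell_\lambda\circ F$ vanishes for fewer than $u$ values of $\lambda$. Avoiding all these values lowers the dimension. ∎

Put $s=2n+1$.

**Lemma 8.** *Let $e\in\{0,\dots,K\}^{\mathcal F}$. Let $\psi$ be a tuple of boundedly many Laurent polynomials over $\mathbb F_p$ in the $z_g$, each with small degree and a small number of terms. Then in time $(LK\log p)^{O(1)}$ one can describe $\psi(V_e)$ by a small number of polynomials of small degree.*

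*Proof.* Write $\psi$ as a tuple of polynomials in $z_0$ and the $z_g$, and lift the coefficients to $\mathbb Z$. For $\boldsymbol\lambda\in\{0,\dots,(M+1)\delta\}^s$, let $Y_{\boldsymbol\lambda}$ be the image of $X_e$ under
$$z\mapsto(z_{x_1},\dots,z_{x_n},z_0,\ell_{\boldsymbol\lambda}(z),\psi(z)).$$
The first $n+1$ coordinates generate the coordinate ring of $X_e$. So $Y_{\boldsymbol\lambda}$ is closed and irreducible. Its degree is at most a small number $d$, and it lies in a space of bounded dimension.

The integer polynomials of degree at most $d$ vanishing on $Y_{\boldsymbol\lambda}$ form the kernel of an integer matrix of polynomial size, obtained by substituting the parametrization by $x$. Compute a basis of this lattice [KB]. The lattice is saturated, so this is also a basis of the corresponding module over $O$. By Lemma 6 with $a=1$, the reductions of the basis polynomials define exactly the set of reductions of the $O$-points of $Y_{\boldsymbol\lambda}$.

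Project this set to the $\psi$-coordinates, obtaining $W_{\boldsymbol\lambda}\supset\psi(V_e)$. Equality holds provided that, on $X_e$, integrality of $\ell_{\boldsymbol\lambda}(z)$ implies integrality of $z$.

Some $\boldsymbol\lambda$ has this property. Take the reduction of the projective closure of $X_e$, and let $W$ be the affine cone over its part at infinity. Then $\dim W\le n+1<s$ and $\deg W\le\delta$. By Lemma 7, some $\ell_{\boldsymbol\lambda}$ vanishes at no nonzero point of $W$. If $z\in X_e$ has $\|z\|>1$, then $z$ divided by its largest coordinate reduces to a nonzero point of $W$. Hence $\|\ell_{\boldsymbol\lambda}(z)\|=\|z\|>1$.

Thus $\psi(V_e)=\bigcap_{\boldsymbol\lambda}W_{\boldsymbol\lambda}$. ∎

**Lemma 9.** *The vectors $e\in\{0,\dots,K\}^{\mathcal G}$ with $V_e\ne\emptyset$ can be listed in time $(LK\log p)^{O(1)}$.*

*Proof.* Start with $\mathcal F=\{x_1,\dots,x_n\}$ and add one polynomial at a time. Try all $K+1$ extensions of each surviving vector, and test $V_e\ne\emptyset$ by Lemma 8. It remains to bound the number of survivors at each stage. We adapt the zero-pattern argument of [RBG].

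Choose $\pi_0,\dots,\pi_{K+1}\in C$ with $v(\pi_i)=i-\frac12$, and put
$$\varphi_i(y)=\frac{\pi_iy}{(y-\pi_i)(y-\pi_{i+1})}.$$
If $v(y)=i$ then $|\varphi_i(y)|=1$. If $v(y)$ is any other integer then $|\varphi_i(y)|<1$.

For each surviving $e$, choose a point with valuation vector $e$, and form the function $\prod_{g\in\mathcal F}\varphi_{e_g}(g(x))$. The matrix of values of these functions at these points reduces to an invertible diagonal matrix. So the functions are linearly independent. Over the common denominator $\prod_{g,i}(g-\pi_i)$, their numerators have degree at most $MD(K+1)$. Hence there are at most $(MD(K+1)+1)^n$ of them. ∎

The next step is what keeps the oracle in $n$ variables.

**Lemma 10.** *Let $e\in\{0,\dots,K\}^{\mathcal G}$ with $V_e\ne\emptyset$. In time $(LK\log p)^{O(1)}$ one can find an injective map $\psi:V_e\to\mathbb A^s\times\mathbb A^1$, of the kind in Lemma 8, such that every nonempty fibre of $\psi(V_e)$ over $\mathbb A^s$ is cofinite in $\mathbb A^1$.*

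*Proof.* Put $\sigma=\sigma_n(e)$. Call $g\in\mathcal G_n$ *extremal* if $g'\ne0$ and $e_g-e_{g'}=\sigma$. Define a linear map $\mathcal D$ by $(\mathcal Dz)_g=z_{g'}$ for extremal $g$, and $(\mathcal Dz)_g=0$ for all other $g\in\mathcal G$. Since $\mathcal D^{D+1}=0$ and $p>D+1$, the maps $\exp(u\mathcal D)$ form an action of the additive group.

For $u\in O$ and $g\in\mathcal G_n$, Taylor's formula reads
$$\frac{g(x_1,\dots,x_n+p^\sigma u)}{p^{e_g}}=\sum_l\frac{u^l}{l!}\;p^{\,l\sigma+e_{g^{(l)}}-e_g}\;\frac{g^{(l)}(x)}{p^{e_{g^{(l)}}}}.$$
The middle exponent is nonnegative. It is zero exactly when $g,\dots,g^{(l-1)}$ are all extremal. So this translation acts on reductions as $\exp(\bar u\mathcal D)$. It follows that, for $z\in V_e$, the point $\exp(u\mathcal D)z$ lies in $V_e$ whenever its coordinates are nonzero. This holds for all but finitely many $u\in\overline{\mathbb F}_p$.

Choose an extremal $g$ of least degree in $x_n$, so that $g'$ is not extremal. Put
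$$\theta(z)=z_g/z_{g'},\qquad\eta(z)=\exp(-\theta(z)\mathcal D)z.$$
The action of $u$ adds $u$ to $\theta$ and fixes $\eta$. The pair $(\eta,\theta)$ is injective, and $\eta(V_e)$ lies in the closure $\overline{V_e}\subset\mathbb A^M$.

Every map $\psi=(\ell_{\boldsymbol\lambda}\circ\eta,\theta)$ thus has the required fibres. Apply Lemma 7 to $W=\overline{V_e}\times\overline{V_e}$, with $F(z,z')=z-z'$ and $t=s$. It shows that $\psi$ is injective for some $\boldsymbol\lambda$ with small entries.

We can recognize such a $\boldsymbol\lambda$. The map $\psi$ is injective exactly when, for each coordinate $z_g$, the projection $(\psi,z_g)(V_e)\to\psi(V_e)$ is injective. This is testable by Lemma 8 and quantifier elimination. ∎

**Proposition 11.** *For $e$ as in Lemma 10, $c(e)$ can be computed in time $(LK\log p)^{O(1)}$ with the oracle of Theorem A.*

*Proof.* A bijection that commutes with Frobenius preserves the number of $\mathbb F_p$-points. Let $Y_1\subset\mathbb A^s$ be the projection of $\psi(V_e)$, and put $Y_2=(Y_1\times\mathbb A^1)\setminus\psi(V_e)$. Then
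$$c(e)=p\,\#Y_1(\mathbb F_p)-\#Y_2(\mathbb F_p).$$
By Lemma 10, both $Y_1$ and $Y_2$ have dimension at most $n-1$.

So it suffices to count points on a constructible set $Y$ of dimension $r\le n-1$, in a space of bounded dimension. For an $n$-tuple $\boldsymbol\lambda$, let $Y'$ be the set of points of $Y$ that share their image under $\ell_{\boldsymbol\lambda}$ with another point of $Y$. By Lemma 7, applied to $\overline Y\times\overline Y$, some $\boldsymbol\lambda$ with small entries gives $\dim Y'\le2r-n<r$. Find one by trial.

The map $\ell_{\boldsymbol\lambda}$ takes $Y\setminus Y'$ bijectively onto a constructible subset of $\mathbb A^n$. Write that subset as a disjoint union of sets $\{h_1=\dots=h_u=0,\ h_0\ne0\}$, and count each with two oracle calls. Then recurse on $Y'$. The recursion has depth at most $n$. ∎

## 7. The degree of the zeta function

Now $p$ is arbitrary again, and $\mathcal F=\mathcal G$. Let $E=\{e\in\mathbb N^{\mathcal G}:c(e)>0\}$. None of the objects in this section has to be computed. We need bounds only on their coefficients, and not on their number.

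**Lemma 12.** *There is a small integer $A$ with the following property. Let $e,e'\in\mathbb N^{\mathcal G}$. Suppose that for every $\alpha\in\{-2\delta,\dots,2\delta\}^{\mathcal G}$, the numbers $\alpha\cdot e$ and $\alpha\cdot e'$ are equal, or both greater than $A$, or both less than $-A$. Then $c(e)=c(e')$.*

*Proof.* Extend $e$ by $e_0=-\sum_ge_g$, and extend $e'$ likewise. Then $X_e$ is obtained from $X_{\mathbf 0}$ by dividing the $i$-th coordinate by $p^{e_i}$.

Restrict the monomials $z^\alpha$ of degree at most $\delta$ to $X_{\mathbf 0}$, and multiply them by $(\prod g)^\delta$. They become integer polynomials in $x$ of small degree and small bit length. Use their coefficient vectors as the columns of a matrix, and delete dependent rows. The number of rows is small. So the nonzero maximal minors have valuations in $[0,h_1]$ for some small $h_1$. Put $A=h_1+\delta r_1$.

Divide column $\alpha$ by $p^{\alpha\cdot e'}$, and choose a set $\mathcal B$ of columns whose maximal minor has the largest absolute value. For $\alpha\notin\mathcal B$, Cramer's rule gives a relation $z^\alpha=\sum_{\beta\in\mathcal B}m_{\alpha\beta}z^\beta$ on $X_{\mathbf 0}$. Each nonzero $m_{\alpha\beta}$ has valuation in $[-h_1,h_1]$. The polynomials
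$$F^{e'}_\alpha=z^\alpha-\sum_{\beta\in\mathcal B}m_{\alpha\beta}\,p^{(\beta-\alpha)\cdot e'}z^\beta$$
vanish on $X_{e'}$, and are integral by the choice of $\mathcal B$. The monomials in $\mathcal B$ are linearly independent on $X_{e'}$. So the $F_\alpha^{e'}$ generate the $O$-module of integral polynomials of degree at most $\delta$ that vanish on $X_{e'}$.

Define $F^e_\alpha$ by the same formula, with the same $\mathcal B$. It vanishes on $X_e$. The hypothesis applies to the linear forms $(\beta-\alpha)\cdot e$. When $m_{\alpha\beta}\ne0$, the alternative "both less than $-A$" is excluded by integrality. Hence
$$\|F^e_\alpha-F^{e'}_\alpha\|<p^{-\delta r_1}.$$

Take a box counted by $c(e)$. By Theorem 3 it has a $\mathbb Q_p$-point, which gives a $\mathbb Z_p$-point $z$ of $X_e$. The box is then $B_n((p^{e_g}z_g)_g)$. By the above, every integral $H$ of degree at most $\delta$ vanishing on $X_{e'}$ has $|H(z)|<p^{-\delta r_1}$. By Lemma 6, $X_{e'}$ has a point within distance less than $p^{-r_1}$ of $z$.

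The coordinates of $z$ are units, and $p^{-r_1}<\varepsilon_j$ for all $j$. So $B_n((p^{e'_g}z_g)_g)$ is nonempty. Distinct boxes give distinct boxes, so $c(e)\le c(e')$. Symmetry gives equality. ∎

**Lemma 13.** *The set $E$ lies in a finite union of affine spaces of the form*
$$\{e:\ qe_g=a_g\cdot e_I+b_g\ \text{ for all }g\notin I\},$$
*where $I\subset\mathcal G$ has $n$ elements, $q\ge1$, and $q$, $b_g$ and the entries of $a_g$ are small integers.*

*Proof.* Let $\Omega\supset C$ be an algebraically closed valued field with value group $\mathbb R$. By the Bieri–Groves theorem ([BG]; [MS, §§3.2–3.3]), the vectors $(v(g(x)))_g$, for $x\in\Omega^n$ with all $g(x)\ne0$, form a finite union of $n$-dimensional polyhedra defined over $\mathbb Q$. This union contains $E$.

Fix one polyhedron. Choose $I$ so that its affine span has equations $e_g=\tilde a_g\cdot e_I+\tilde b_g$ with rational coefficients. Choose a point $e$ of the polyhedron such that $1$ and the $e_i$, $i\in I$, are linearly independent over $\mathbb Q$. Let $x\in\Omega^n$ realize $e$.

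In any polynomial over $\mathbb Q$ in the $g(x)$, $g\in I$, the terms have distinct valuations. So these $n$ elements are algebraically independent, and the field they generate has value group $\mathbb Z+\sum_{i\in I}\mathbb Ze_i$. By Bézout, $\mathbb Q(x)$ has degree at most $D^n$ over this field. The index $q$ of the value groups is therefore at most $D^n$. It follows that all $q\tilde a_g$ and $q\tilde b_g$ are integral.

To bound them, fix $g\notin I$. By counting dimensions and Cramer's rule, the $n+1$ polynomials in $I\cup\{g\}$ satisfy a nonzero integer polynomial relation of small degree and small bit length. At $x$, two of its terms have equal valuation. By the independence of $1$ and the $e_i$, these two terms contain different powers of $g$. Solving for $e_g$ shows that $\tilde a_g$ and $\tilde b_g$ are small in absolute value. ∎

**Proposition 14.** *The set $E$ is a finite disjoint union of sets*
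$$e^0+\mathbb N\omega_1+\dots+\mathbb N\omega_t\qquad(0\le t\le n).\tag{5}$$
*Here the $\omega_i$ are linearly independent, and $e^0$ and the $\omega_i$ have small nonnegative integer entries. On each set $c$ is constant, and adding $\omega_i$ increases $w$ and $o$ by fixed small integers $a_i\ge1$ and $b_i\ge0$.*

*Proof.* Order the affine spaces of Lemma 13, and assign each $e\in E$ to the first one containing it. Fix one space and one residue class $e_I=u_0+qu$, with $u_0\in\{0,\dots,q-1\}^n$ and $u\in\mathbb N^n$. Then $e$ is an affine function of $u$ with integral linear part. So either all the resulting vectors $e$ are integral or none is. Assume that they are.

Cut $u$-space by the hyperplanes $\alpha\cdot e=i$, with $\alpha$ as in Lemma 12 and $i$ an integer in $[-A,A]$. Cut it also by the equations of the other affine spaces. All these hyperplanes have small integer coefficients.

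Consider the points of $\mathbb N^n$ in one relatively open face of this arrangement. By Lemma 12, either all or none of them give vectors of $E$ assigned to our space. In the first case $c$ is constant on them. Moreover, the maxima and the minimum defining $w$ and $o$ are attained at fixed indices, so $w$ and $o$ are affine.

These points are the integer points of a polyhedron $\{u\ge0,\ Pu\ge b\}$ with small integer data. By Cramer's rule, the pointed cone
$$\{(u,\nu):u\ge0,\ \nu\ge0,\ Pu\ge\nu b\}\subset\mathbb R^{n+1}$$
is generated by small integer vectors. Partition it into relatively open simplicial cones spanned by these vectors. In such a cone, with generators $v_i$, each integer point is uniquely an integer point of $\sum(0,1]v_i$ plus an element of $\sum\mathbb Nv_i$.

For points with $\nu=1$, the first summand has $\nu=1$, and the second uses only generators with $\nu=0$. There are at most $n$ such generators. This gives the sets (5). The $\omega_i$ are nonnegative because $E$ is, so $b_i\ge0$. Finally, $a_i\ge1$ because $\sum c(e)p^{-w(e)}$ converges. ∎

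## 8. Proofs of the main theorems

Let $S$ be a small integer bounding all $a_i$, all $b_i$, and all entries of the vectors $e^0$ in Proposition 14. We may take $S$ to be a fixed power of $L$.

**Proof of Theorem D.** By (3), the set (5) contributes
$$\frac{c(e^0)\,p^{-w(e^0)}\,T^{o(e^0)}}{\prod_{i\le t}(1-p^{-a_i}T^{b_i})}$$
to $Z(T)$. Factors with $b_i=0$ are nonzero constants. The product of the others divides $\prod_{a,b=1}^S(1-p^{-a}T^b)^n$, which has degree at most $nS^3$. Also $o(e^0)\le S$. ∎

**Proof of Theorem A.** Compute $N_k$ by (4). For $p\le p_0$ use Proposition 5. For $p>p_0$ use Lemma 9 and Proposition 11. The values $N_k$ for $k\le S+nS^3+1$ give $Z(T)$ up to degree $S+nS^3$. Multiplying by the known denominator in Theorem D and truncating gives the numerator exactly. ∎

**Proof of Theorem B.** Harvey [Ha, Theorem 1.3] counts the $\mathbb F_p$-points of a degree $d$ hypersurface in a torus of fixed dimension, deterministically, in time $d^{O(1)}\sqrt p\,(\log p)^{O(1)}$. We use this to answer the oracle queries.

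Let $F=(h_1,\dots,h_u)$ be a query of degree at most $d$. If $p\le ud^{n+1}$, use brute force. Otherwise, by Lemma 7, the answer is the minimum over $\boldsymbol\lambda\in\{0,\dots,ud^{n+1}\}^{n+1}$ of the number of zeros of the $n+1$ polynomials $\ell_{\boldsymbol\lambda}\circ F$. Inclusion–exclusion over products of these polynomials reduces the count to hypersurfaces. Partitioning $\mathbb A^n$ into $2^n$ tori then reduces it to Harvey's theorem. ∎

**Proof of Theorem C.**

*Zeros modulo $p^k$.* By (4), there is a zero exactly when some admissible box has $o(e)\ge k$. Any integer point of such a box is a solution. For $p\le p_0$, or for fixed $p$, Proposition 5 finds one deterministically.

For $p>p_0$ we use the theorem of Huang and Wong [HW]: in a fixed number of variables, one can decide whether a system has a solution over $\mathbb F_p$, and find one, in randomized polynomial time. An inequation costs one extra variable. Apply this to $\psi(V_e)$ from Lemma 10, for each $e$ from Lemma 9 with $o(e)\ge k$. This decides solvability.

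Given an $\mathbb F_p$-point of $\psi(V_e)$, the sets $(\psi,z_g)(V_e)$ give the coordinates of its preimage in $V_e(\mathbb F_p)$. Lift these to integers and multiply by $p^{e_g}$, obtaining a rational box $B_n(z)$.

We find an integer point of this box one coordinate at a time. Given $a\in\mathbb Z^{j-1}\cap B_{j-1}(z)$, the $\mathbb Q_p$-points of the fibre over $a$ form a coset of $p^l\mathbb Z_p$ with $l\le K+1$. By the proof of Theorem 3, this coset contains a root of the nonconstant polynomial $g_*(a,y)-z_{g_*}$. Compute the roots of this polynomial in $\mathbb Z_p$ to precision $p^{K+1}$, in randomized polynomial time [CG], and test each for membership.

*Zeros in $\mathbb Z_p^n$.* If there is no zero, then $o$ is bounded on $E$ by compactness. So all $b_i$ vanish, $o\le S$ on $E$, and $N_{S+1}=0$ by (3). Thus a zero exists exactly when $N_{S+1}>0$.

*Zeros in $\mathbb Q_p^n$.* For $J\subset\{1,\dots,n\}$, let $f^J$ be obtained from $f$ by replacing $x_j$ with $1/x_j$ for $j\in J$ and clearing denominators. Enlarge $S$ so that it serves for all $2^n$ systems $f^J$.

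If $f$ has a zero in $\mathbb Q_p^n$, then some $f^J$ has a zero $y\in\mathbb Z_p^n$ with $y_j\ne0$ for all $j\in J$. Apply Proposition 14 to $f^J$, and approach $y$ by points of $U_n\cap\mathbb Z_p^n$. Some set (5) then contains a sequence along which $o\to\infty$, while the entries $e_{x_j}$, $j\in J$, stay bounded. So some $\omega_i$ has $b_i>0$ and has entry $0$ at every $x_j$ with $j\in J$.

Choose points of $\mathbb Z_p^n$ with valuation vectors $e^0+\nu\omega_i$, for $\nu\in\mathbb N$. They accumulate at a zero $y'$ of $f^J$ with $v(y'_j)\le S$ for all $j\in J$. Hence $f$ has a zero in $p^{-S}\mathbb Z_p^n$.

It therefore suffices to test the integer system $p^{SL}f(x/p^S)$ for a zero in $\mathbb Z_p^n$. Its size is $(L\log p)^{O(1)}$. ∎
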